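\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newenvironment{proof}{\par\noindent{\bf Proof:}}{\hfill$\blacksquare$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\NEC}{\mathrm{NEC}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\code}[1]{\langle #1\rangle}

\title{The Approximability of Optimal Collaterals\\ in Investment Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the investment networks of Babaioff, Kolumbus and Winter, in which firms invest in one another and a planner seeks the least total collateral that makes full investment the only equilibrium. They showed that acyclic networks need no collateral beyond what the enterprises need in isolation, whereas cycles can make the optimum much larger and NP-hard to compute.

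We determine how well the optimum can be approximated. For $n$ firms and every $\eps>0$, a factor of $(1+\eps)n$ is achievable in polynomial time, and a factor of $n^{1-\eps}$ is NP-hard. It is even NP-hard to tell whether the network multiplies the required collateral by at most $1+\eps$ or by at least $n^{1-\eps}$. This holds when all enterprises have the same cost and interest rate, each has at most three investors, and every investment is of size $1$ or $3$. For acyclic networks of arbitrary degree we give a fully polynomial approximation scheme, and we characterize all the networks that need no excess collateral. Our hardness proof also gives $n^{1-\eps}$ NP-hardness for the minimum satisfying assignment of a monotone circuit and for target set selection.
\end{abstract}

\section{Introduction}
A profitable enterprise may go unfunded because each investor fears that the others will stay out. Collaterals remove this fear, and if they succeed they are never paid. When the investors run enterprises of their own, however, incentives are not enough: an investor whose own enterprise is unfunded defaults, and her investment disappears with her. A planner must then decide which firms to secure first, and may have to secure them at a high price.

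Babaioff, Kolumbus and Winter \cite{BKW} introduced a model of this problem. They measured the effect of the network by the \emph{Network Excess Collaterals} (NEC), which compares the optimal total collateral with the sum of the optima of the separate enterprises. Their main theorems state that the NEC is $1$ in acyclic networks, that it is unbounded in cyclic ones, and that cycles make exact optimization NP-hard even if each enterprise can be solved separately. Their algorithm for acyclic networks is exponential in the number of investors per enterprise. These results leave open whether a planner can efficiently come \emph{close} to the optimum. We answer this question for both kinds of networks.

In Section \ref{sec:char} we describe viable collateral schemes through the order in which firms become safe from default. In Section \ref{sec:single} we give a fully polynomial-time approximation scheme (FPTAS) for one enterprise, which works also when only some of the investors may be used to cover its cost.

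Section \ref{sec:networks} treats networks. We give a necessary and sufficient condition for the absence of excess collaterals, which can be tested in polynomial time when degrees are bounded (Theorem \ref{thm:noexcess}). We then give a $(1+\eps)s$-approximation, where $s\le n$ is the size of the largest strongly connected component (Theorem \ref{thm:approx}). For acyclic networks this is an FPTAS.

Our main result, in Section \ref{sec:hard}, is that the exponent of this guarantee is optimal: approximation within $n^{1-\eps}$ is NP-hard, even when all degrees and all parameters are at most $3$ (Theorem \ref{thm:main}). Under the Exponential Time Hypothesis (ETH), and with amounts of size $\mathcal O(n)$, the factor rises to $n/2^{\mathcal O((\log\log n)^2)}$ (Theorem \ref{thm:eth}). The central step is a new gap theorem for monotone circuits (Theorem \ref{thm:circuits}). Its proof does not use the PCP theorem, and the only substantial outside result it needs is an explicit randomness extractor.

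\medskip
\noindent\textbf{Discussion of the literature:}
The closest work is \cite{BKW}, whose single-enterprise model is related to that of Halac, Kremer and Winter \cite{HKW}. We know of no earlier approximation algorithm or inapproximability theorem for the collateral problem. The hardness theorem for cycles in \cite[Theorem 5]{BKW} starts from directed feedback vertex set.\footnote{The argument printed there asserts that, in an optimal solution, every cycle of the constructed network contains an enterprise paying $k+1$. For the complete directed graph on three vertices, where $k=3$, the enterprises can pay $4,2,2$, so this step appears to need an amendment. We do not rely on it, and Theorem \ref{thm:main} implies the statement of that theorem.} That problem has a polylogarithmic approximation \cite{ENSS}, so we start elsewhere.

The problem of finding a minimum-weight satisfying assignment of a monotone circuit goes back to \cite{ABMP,GM}. Dinur and Safra \cite{DS} proved NP-hardness of approximation within $2^{\log^{1-o(1)}n}$. For target set selection, Chen \cite{Chen} excluded a factor of $2^{\log^{1-\eps}n}$ unless NP has quasi-polynomial algorithms. Polynomial factors were obtained by Charikar, Naamad and Wirth \cite{CNW} from a conjecture on planted dense subgraphs, with exponent $1/3-\eps$ in the circuit size and $1/2-\eps$ for target set selection. We obtain the exponent $1-\eps$ for both problems from $\mathrm P\ne\mathrm{NP}$. Our circuits are deep, which is unavoidable in view of the algorithms of Chlamt\'a\v{c}, Makarychev and Vakilian \cite{CMV} for bounded depth. See \cite{GLRZ} for a recent account of the area and for parameterized results.

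Our construction borrows several ideas. Umans \cite{Umans} used dispersers to prove polynomial-factor hardness for circuits that \emph{may contain negations} and are only promised to compute a monotone function; see also the improved dispersers of \cite{TUZ}. We encode witnesses in a similar way, but default cascades cannot simulate negations. Marx \cite{Marx} created gaps in circuits without negations by a conjunction over a perfect hash family, at a cost exponential in the weight of the solution. We use such a conjunction too. To keep its size polynomial we grow a list of candidate witnesses one bit at a time, as is familiar from list decoding \cite{GL}, and store the list in a hash table built from monotone gates. The final amplification, by composing a circuit with itself, is standard \cite{ABMP,AR}.

\section{Model}\label{sec:model}
\subsection{The Investment Game}
We use the model of \cite{BKW}. There are $n$ firms, forming the vertices of a directed graph $G=(V,E)$ without loops or parallel edges. An edge $(k,i)$ of weight $x_{ki}>0$ is an opportunity for firm $i$ to invest $x_{ki}$ in firm $k$; we call $i$ an \emph{investor} of $k$. Firms with investors are \emph{enterprises}, and the others are \emph{spikes}. Enterprise $k$ has a cost $Z_k\ge0$ and an interest rate $\alpha_k>0$. For a spike $i$ we put $Z_i=0$. For $S\subseteq E$ write $y_k(S)=\sum_{i:(k,i)\in S}x_{ki}$. All enterprises are assumed profitable: $(1+\alpha_k)(y_k(E)-Z_k)\ge y_k(E)$. Input numbers are rationals written in binary.

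Each firm chooses to \emph{cooperate} or \emph{defect} on each of its opportunities. Let $K$ be the set of cooperate edges. A firm that raises less than its cost defaults and its investments are deleted, and this is repeated until no new firm defaults. Call $S\subseteq E$ \emph{self-supporting} if $y_i(S)\ge Z_i$ for every $(k,i)\in S$. The surviving edges, called \emph{invest edges}, form the largest self-supporting subset $I(K)$ of $K$.

Given collaterals $c_{ki}\ge0$, the payoff of $i$ from $(k,i)$ is $x_{ki}$ if she defects, and $0$ if she cooperates but defaults. On an invest edge it is $\max\{R_{ki},\min\{R_{ki}+c_{ki},x_{ki}\}\}$, where
\[
R_{ki}=x_{ki}\max\{0,(1+\alpha_k)(1-Z_k/y)\},\qquad y=y_k(I(K)).
\]
Payoffs are added over edges, and ties are resolved by an infinitesimal bonus for each cooperate edge. An invest edge therefore pays at least $x_{ki}$ exactly when $c_{ki}\ge x_{ki}f_k(y)$, where
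\begin{equation}\label{eq:f}
f_k(y)=\min\Big\{1,\ \max\Big\{0,\ \frac{(1+\alpha_k)Z_k}{y}-\alpha_k\Big\}\Big\}.
\end{equation}
The function $f_k$ is non-increasing. It equals $1$ for $0<y\le Z_k$ and is convex for $y\ge Z_k$.

\subsection{The Mechanism-Design Problem}
A collateral matrix is \emph{viable} if cooperation on all edges is the unique Nash equilibrium. Let $C_G$ be the least sum of entries of a viable matrix. If there is none then $C_G=\infty$, and otherwise the network is \emph{solvable}. Let $C_k$ be the optimum for enterprise $k$ in isolation, that is, for the star in which its investors are spikes. When $\sum_kC_k>0$, define
\[
\NEC=\frac{C_G}{\sum_kC_k}.
\]
A \emph{$\rho$-approximation} returns, on every solvable network, a viable matrix of total at most $\rho C_G$.

\section{Characterization}\label{sec:char}
An enterprise depends on the rest of the network only until its cost is covered. The following definitions separate this first phase of fundraising from the remainder.

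\begin{definition}\textbf{(queues)}:
A \emph{queue} of enterprise $k$ is an ordering of its investors. The \emph{load} at investor $i$ is the total amount $y$ of the investors up to and including $i$, and her \emph{price} is $x_{ki}f_k(y)$. The \emph{cost} of the queue is the sum of the prices. Its \emph{opening} is its shortest prefix with total amount at least $Z_k$.
\end{definition}

\begin{definition}\textbf{(plans)}:
A \emph{plan} consists of a queue for each enterprise and a linear order $\prec$ on the firms, such that $i\prec k$ whenever $i$ is in the opening of the queue of $k$. Its cost is the sum of the costs of its queues.
\end{definition}

The next proposition refines the description by iterated dominance in \cite[Propositions 2 and 4]{BKW}. Its proof is in Appendix \ref{app:proofs}.

\begin{proposition}\label{prop:plans}\textbf{(viability and plans)}:
A collateral matrix is viable if and only if there is a plan in which every price is at most the corresponding collateral. In particular, $C_G$ is the least cost of a plan, and $C_k$ is the least cost of a queue of $k$.
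\end{proposition}

For $A\subseteq V$, let $g_k(A)$ be the least cost of a queue of $k$ whose opening is contained in $A$, or $\infty$ if there is no such queue. Enlarging $A$ cannot increase $g_k(A)$, and $g_k(V)=C_k$. For spikes we put $g_k\equiv0$.

\section{Single Enterprise}\label{sec:single}
Fix an enterprise with $d$ investors and omit its index. Write $x(S)=\sum_{i\in S}x_i$. The value $g(A)$ can be computed with $\mathcal O(2^dd)$ arithmetic operations by dynamic programming over sets of investors. Indeed, the price of an investor depends only on the set $S$ that precedes her, and an investor outside $A$ may follow $S$ exactly when $x(S)\ge Z$.

Exact computation is NP-hard already for $A=V$ \cite[Theorem 2]{BKW}, but any relative accuracy can be reached efficiently. As in \cite[Theorem 1]{BKW}, the late investors can be sorted by size. If we then scan the investors from smallest to largest, a single number summarizes the effect of past choices, and rounding in the manner of knapsack algorithms \cite{IK} applies.

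\begin{theorem}\label{thm:star}\textbf{(approximation for one enterprise)}:
Given $A$ and $\eps\in(0,1]$, one can find a queue with opening in $A$ and cost at most $(1+\eps)g(A)$, or determine that $g(A)=\infty$, in time polynomial in the input length and $1/\eps$.
\end{theorem}
\begin{proof}
We may assume that $A$ contains only investors. If $Z=0$, every queue is free and has an empty opening. If $x(A)<Z$, then $g(A)=\infty$. So assume $0<Z\le x(A)$.

Suppose that two consecutive investors after the opening have amounts $u<v$, in this order, and let $y$ be the load at the second. Since $y-v\ge Z$, convexity gives $vf(y-u)\le uf(y-v)+(v-u)f(y)$, that is,
\[
vf(y-u)+uf(y)\le uf(y-v)+vf(y).
\]
Exchanging the two does not raise the cost. Hence some optimal queue has non-increasing amounts after its opening.

Try every $p\in A$ as the last member of the opening, and number the other investors so that $x_1\ge\dots\ge x_{d-1}$. For $S\subseteq A\setminus\{p\}$ with $x(S)+x_p\ge Z$, put
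\[
\Phi(p,S)=x(S)+x_pf\big(x(S)+x_p\big)+\sum_{j\in[d-1]\setminus S}x_j\,f\Big(x_p+\sum_{l\le j}x_l+\sum_{l\in S,\ l>j}x_l\Big).
\]
The queue consisting of $S$, then $p$, then the others by index has its opening in $A$. It costs at most $\Phi(p,S)$, since $f\le1$, with equality if $x(S)<Z$. Together with the exchange argument, this gives $g(A)=\min\Phi(p,S)$.

For fixed $p$, decide membership in $S$ for $j=d-1,\dots,1$. A state $(a,q)$ records the amount placed in $S$ and the cost incurred so far, starting from $(0,0)$. Step $j$ leads to $(a+x_j,q+x_j)$, which is allowed if $j\in A$, or to
\[
\big(a,\ q+x_jf(x_p+x_1+\dots+x_j+a)\big).
\]
At the end, discard states with $a+x_p<Z$, add $x_pf(a+x_p)$ to $q$, and take the best state.

Let $\delta=\eps/(2d)$. After each step, group the states according to the interval $[(1+\delta)^l,(1+\delta)^{l+1})$, $l\in\mathbb Z$, that contains $q$, with a separate group for $q=0$. Keep one state with the largest $a$ in each group. A larger $a$ never raises a later cost or prevents feasibility. By induction, for each state $(a,q)$ reachable in $h$ steps of the unrounded process, we keep a state $(a',q')$ with $a'\ge a$ and $q'\le(1+\delta)^hq$. The total loss is at most $(1+\delta)^d\le1+\eps$. Every $q$ is a sum of at most $d$ rationals of polynomial bit length, so the number of groups is polynomial in the input length and $1/\eps$.
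\end{proof}

\section{Investment Networks}\label{sec:networks}
\subsection{Networks without Excess Collaterals}
Acyclicity is sufficient for $C_G=\sum_kC_k$ \cite[Theorem 3]{BKW}. The exact condition is that the enterprises can be secured one after another, each by one of its own optimal queues.

\begin{theorem}\label{thm:noexcess}\textbf{(no excess collaterals)}:
Start with the set $A$ of spikes. As long as some enterprise $k\notin A$ satisfies $g_k(A)=C_k$, add it to $A$. Then $C_G=\sum_kC_k$ if and only if the process ends with $A=V$. If every enterprise has at most $d$ investors, the test takes $\mathcal O(2^ddn^2)$ arithmetic operations.
\end{theorem}
\begin{proof}
Every plan costs at least $\sum_kC_k$, and if the process reaches $V$, its order gives a plan of this cost. Conversely, in a plan of this cost every queue is optimal. If $A\ne V$, the first firm $k\notin A$ in that plan has its opening in $A$, so $g_k(A)=C_k$ and the process continues. The test evaluates at most $n^2$ values $g_k(A)$.
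\end{proof}

Among conditions on the graph alone, acyclicity cannot be relaxed. The unbounded excess shown for one graph in \cite[Theorem 4]{BKW} occurs on every cyclic graph in which all firms can reach a spike. (This last condition is necessary for solvability when enterprise costs are positive.) The proof is in Appendix \ref{app:proofs}.

\begin{proposition}\label{prop:cycles}\textbf{(every cycle can be costly)}:
Suppose that $G$ has a directed cycle and that every firm has a directed path to a spike. For every $R$ there is a solvable instance on $G$ with $\NEC>R$.
\end{proposition}

\subsection{General Graphs}
We next secure the firms greedily, always choosing the one that is currently cheapest. The loss is confined to the strongly connected components.

\begin{theorem}\label{thm:approx}\textbf{(approximation for networks)}:
Let $s$ be the largest size of a strongly connected component of $G$, and let $\eps\in(0,1]$. There is a $(1+\eps)s$-approximation with running time polynomial in the input length and $1/\eps$. There is also a $(1+\eps)$-approximation whose running time is $2^s$ times such a polynomial. In particular, there is an FPTAS for acyclic networks, and more generally for $s=\mathcal O(\log n)$.
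\end{theorem}
\begin{proof}
Let $\tilde g_k(A)$ be the cost of the queue returned by Theorem \ref{thm:star}. Process the components in reverse topological order. When component $Q$ is reached, let $B$ be the union of the earlier components, so that all investors of firms in $Q$ lie in $B\cup Q$. Fix an optimal plan, and let $c^*(Q)$ be the cost of its queues in $Q$.

For the first algorithm, start from $A=B$. Repeatedly append a firm $k\in Q\setminus A$ minimizing $\tilde g_k(A)$, assign it the corresponding queue, and add it to $A$. At every step, the first member $k^*$ of $Q\setminus A$ in the optimal plan has its opening in $A$. The step therefore costs at most $(1+\eps)g_{k^*}(A)\le(1+\eps)c^*(Q)$. Summing over the $|Q|\le s$ steps and over the components gives a plan of cost at most $(1+\eps)sC_G$.

For the second algorithm, set $h(\emptyset)=0$ and compute, for nonempty $T\subseteq Q$,
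\[
h(T)=\min_{k\in T}\big\{h(T\setminus\{k\})+\tilde g_k(B\cup(T\setminus\{k\}))\big\}.
\]
The minimizers give an order and queues for $Q$, and the order of the optimal plan shows that $h(Q)\le(1+\eps)c^*(Q)$. In both cases the prices of the resulting plan are viable by Proposition \ref{prop:plans}.
\end{proof}

\section{Computational Complexity}\label{sec:hard}
Call a network \emph{elementary} if every enterprise has $Z_k=\alpha_k=2$ and at most three investors, every firm has at most two investment opportunities, and every amount is $1$ or $3$. In such a network a queue costs at most $2$ and $C_k\in\{0,2\}$. Thus the NEC of a solvable elementary network, when defined, lies in $[1,n]$. Our main result says that the two ends of this range are hard to tell apart.

\begin{theorem}\label{thm:main}\textbf{(inapproximability due to cycles)}:
For every $\eps\in(0,1)$ it is NP-hard to distinguish solvable elementary networks with $\NEC\le1+\eps$ from those with $\NEC\ge n^{1-\eps}$. It is also NP-hard to approximate $C_G$ within $n^{1-\eps}$ on these networks.
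\end{theorem}

Unless $\mathrm P=\mathrm{NP}$, the bound $1+\eps$ cannot be replaced by $1$, by Theorem \ref{thm:noexcess}. Two different amounts are also needed, since with a single amount all queues of an enterprise have the same cost.

The proof has three parts. We simulate a monotone circuit by a network, we create a gap that is large compared with the number of inputs of a circuit, and we amplify it until it is large compared with the size of the circuit.

\subsection{From Circuits to Networks}
A \emph{monotone circuit} $F$ has input nodes, AND and OR gates with two distinct predecessors each, and one output node. Its size $|F|$ counts inputs and gates. We identify an assignment with its set of true inputs, and let $w(F)\ge1$ be the least size of an accepted set.

A \emph{certificate} is a set of nodes that contains the output, both predecessors of each of its AND gates, and at least one predecessor of each of its OR gates. The inputs in a certificate form an accepted set. Conversely, the nodes that are true on an accepted set form a certificate. Let $\kappa(F)\ge w(F)$ be the least size of a certificate.

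In the network below, one firm, the hub, can fund every input and every AND gate for free. But the hub is safe only after the output is, so a certificate must first be secured without its help.

\begin{lemma}\label{lem:network}\textbf{(simulating a circuit)}:
Given a monotone circuit $H$ and an integer $W\ge1$, one can construct in polynomial time a solvable network with $|H|\le n\le8|H|$ firms, in which $C_k=0$ for all $k$ and
\begin{equation}\label{eq:sim}
C_G=\min_{T}\big(2W\cdot\#\{\text{inputs in }T\}+2\cdot\#\{\text{AND gates in }T\}\big),
\end{equation}
where $T$ ranges over certificates. All parameters are integers of size at most $3W$, and for $W=1$ the network is elementary.
\end{lemma}
\begin{proof}
Create an enterprise for each node of $H$, and one more called the hub. All interest rates are $2$. The other parameters are as follows.
\begin{center}
\begin{tabular}{l|c|l}
Enterprise & $Z$ & Investors (amounts)\\\hline
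hub & $2$ & the output node ($3$)\\
OR gate & $2$ & its two predecessors ($3$ each)\\
AND gate & $2$ & its two predecessors ($1$ each) and the hub ($3$)\\
input & $2W$ & two new spikes ($W$ each) and the hub ($3W$)
\end{tabular}
\end{center}
Each enterprise has an investor of amount $3Z/2$, and so is profitable. By (\ref{eq:f}), a queue that begins with such an investor is free, and its opening consists of that investor alone. Hence $C_k=0$. For an AND gate or an input, an opening that avoids the hub consists of both other investors, and the queue then costs $2$ or $2W$, respectively.

Given a plan, let $T$ be the set of nodes that precede the hub. It contains the output. The opening of each member of $T$ avoids the hub and precedes that member. So $T$ is a certificate, and the plan costs at least the expression in (\ref{eq:sim}). Conversely, given a certificate $T$, order the firms as follows: the spikes, the nodes of $T$ in evaluation order, the hub, and the remaining nodes in evaluation order. Nodes in $T$ open with predecessors in $T$ or with their spikes, and all other enterprises use free queues. This is a plan with exactly the cost in (\ref{eq:sim}).

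It remains to bound the number of opportunities. While some firm $i$ has more than two, create an enterprise $i'$ with $Z=\alpha=2$ whose only investor is $i$, with amount $3$, and transfer two of the previous opportunities of $i$ to $i'$. The queue of $i'$ is free, and requires only that $i\prec i'$. A plan for the old network extends to the new one by inserting $i'$ immediately after $i$. A plan for the new network gives one for the old by deleting $i'$ and restoring $i$ in the two queues. Thus $C_G$ is unchanged. Each such step reduces the surplus of opportunities by one, and there are at most $3|H|+1$ edges initially. Therefore $n\le(3|H|+1)+(3|H|+1)\le8|H|$.
\end{proof}

\subsection{A Gap for Monotone Circuits}
We use the following special case of a theorem of Guruswami, Umans and Vadhan.

\begin{lemma}\label{lem:ext}\textbf{(explicit extractors \cite[Theorem 1.5]{GUV})}:
For all positive integers $\ell,m$ with $2m\le\ell$ there is a map $\Ext:\{0,1\}^\ell\times[D]\to[2^m]$, with $D\le\ell^{\mathcal O(1)}$ and uniformly computable in time $\ell^{\mathcal O(1)}$, with the following property. If $u$ is uniform on a set of at least $2^{2m}$ strings and $r$ is independent and uniform on $[D]$, then $\Ext(u,r)$ is within total variation distance $1/4$ of uniform.
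\end{lemma}

The circuit we build searches for a satisfying assignment of a formula, one variable at a time. Its input specifies which partial assignments may be explored. Few input bits suffice to permit one complete search path, while even half of the bits permit only polynomially many partial assignments. These are kept in a hash table. A collision can corrupt the table, but by monotonicity it can only push the circuit towards acceptance. We therefore run the search with many hash functions, one of which has no collisions, and require all runs to accept.

Below, 3-CNF formulas have no repeated clauses, so their length is polynomial in the number of variables.

\begin{lemma}\label{lem:gap}\textbf{(basic gap)}:
There is an absolute integer constant $b\ge1$ with the following property. Given a 3-CNF formula $\varphi$ on $N\ge2$ variables and $M=2^m$ with $1\le m\le N$, one can construct in time polynomial in $N$ and $M$ a monotone circuit $F$ with $M$ inputs and $|F|\le(NM)^b$, such that
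\begin{enumerate}
\item if $\varphi$ is satisfiable, then $w(F)\le N^b$;
\item if $\varphi$ is unsatisfiable, then $w(F)>M/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Denote the inputs by $z_1,\dots,z_M$, and the set of true inputs by $Y\subseteq[M]$. We allow constants and gates of large fan-in until the end of the proof. Disjunctions and inequalities of vectors are coordinatewise.

\smallskip\noindent\emph{Permitted strings.}
For a binary string $u$ of length between $1$ and $N$, let $\bar u=u10\cdots0$ be its padding to length $2N$. Distinct strings have distinct paddings. Apply Lemma \ref{lem:ext} with $\ell=2N$, and put
\[
\Gamma(u)=\{\Ext(\bar u,r):r\in[D]\},\qquad L(Y)=\{u:\Gamma(u)\subseteq Y\}.
\]
If $|Y|\le M/2$, then $|L(Y)|<M^2$. Otherwise the extractor, applied to the padding of a uniform member of $L(Y)$, would land in $Y$ with probability $1$, and would be at distance at least $1/2$ from uniform.

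\smallskip\noindent\emph{Hash functions.}
We hash modulo primes, as in \cite{FKS}. Let $\mathcal P$ consist of the first $NM^4$ primes, all of which are polynomially bounded in $N$ and $M$. Read $\bar u$ as an integer and put $h_p(u)=\bar u\bmod p$. A nonzero difference $\bar u-\bar u'$ has fewer than $2N$ prime divisors, and a set of fewer than $M^2$ strings has fewer than $M^4/2$ pairs. Consequently,
\begin{equation}\label{eq:hash}
|Y|\le M/2\quad\Longrightarrow\quad h_p\text{ is injective on }L(Y)\text{ for some }p\in\mathcal P.
\end{equation}

\smallskip\noindent\emph{Computing without negations.}
Represent $u\in\{0,1\}^j$ by
\[
\code u=(1,u_1,1-u_1,\dots,u_j,1-u_j),
\]
and let the zero vector $\mathbf 0$ represent an empty cell. An ordinary Boolean circuit for a map $\psi$ on $\{0,1\}^j$ yields, with linear overhead, a circuit $\psi^+$ without negations such that $\psi^+(\code u)=\psi(u)$ and $\psi^+(\mathbf 0)=\mathbf 0$. To obtain it, compute each gate together with its complement by De Morgan's laws, and take the AND of each output with the leading coordinate.

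For $p\in\mathcal P$, $0\le j<N$, $\beta\in\{0,1\}$ and a residue $a$ modulo $p$, we construct a polynomial-size circuit $\Lambda_{p,j,\beta,a}$ without negations such that $\Lambda_{p,j,\beta,a}(\mathbf 0,Y)=\mathbf 0$ and, for $u\in\{0,1\}^j$,
\begin{equation}\label{eq:step}
\Lambda_{p,j,\beta,a}(\code u,Y)=
\begin{cases}
\code{u\beta}&\text{if }h_p(u\beta)=a\text{ and }u\beta\in L(Y),\\
\mathbf 0&\text{otherwise.}
\end{cases}
\end{equation}
Apply the preceding conversion to the polynomial-time map that sends $u$ to the vector $\code{u\beta}$, the bit $e$ indicating $h_p(u\beta)=a$, and the bits $o_v$ indicating $v\notin\Gamma(u\beta)$, for $v\in[M]$. Then take the AND of each coordinate of the vector with $e\wedge\bigwedge_v(o_v\vee z_v)$. This gives (\ref{eq:step}). Since no negation is used, the circuit is monotone in both arguments, including on vectors that do not represent a string.

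\smallskip\noindent\emph{The circuit.}
For each $p\in\mathcal P$, level $0\le j\le N$ and residue $a$, define a cell $\xi_{p,j,a}$ of $2j+1$ wires. All cells of level $0$ hold the constant $(1)$, which represents the empty string. Put
\begin{equation}\label{eq:cells}
\xi_{p,j+1,a}=\bigvee_{a'}\ \bigvee_{\beta\in\{0,1\}}\Lambda_{p,j,\beta,a}(\xi_{p,j,a'},Y),
\qquad
F_0(Y)=\bigwedge_{p\in\mathcal P}\ \bigvee_a\varphi^+(\xi_{p,N,a}).
\end{equation}
The size and the construction time are polynomial in $N$ and $M$.

\smallskip\noindent\emph{The satisfiable case.}
Let $\sigma$ satisfy $\varphi$, let $\sigma^j$ be its prefix of length $j$, and take $Y=\bigcup_{j=1}^N\Gamma(\sigma^j)$. Then $1\le|Y|\le ND$. For every $p$, induction on $j\ge1$, using (\ref{eq:step}) and monotonicity, gives
\[
\xi_{p,j,h_p(\sigma^j)}\ge\code{\sigma^j}.
\]
Since $\varphi^+$ is monotone and $\varphi^+(\code\sigma)=1$, we get $F_0(Y)=1$.

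\smallskip\noindent\emph{The unsatisfiable case.}
Let $|Y|\le M/2$, and choose $p$ by (\ref{eq:hash}). We claim that each cell $\xi_{p,j,a}$ is either $\mathbf 0$ or $\code u$ for some $u\in\{0,1\}^j$. This holds at level $0$. If it holds at level $j$, then by (\ref{eq:step}) each nonzero term in the disjunction defining $\xi_{p,j+1,a}$ is $\code{u'}$ for a string $u'\in L(Y)$ with $h_p(u')=a$. There is at most one such string, which proves the claim. As $\varphi$ is unsatisfiable, $\varphi^+$ vanishes on every cell $\xi_{p,N,a}$. Hence $F_0(Y)=0$.

\smallskip
Finally, let $F=(F_0\wedge\bigvee_vz_v)\vee\bigwedge_vz_v$. Both conclusions hold for $F$. It is not constant, so constants and repeated predecessors can be eliminated and large gates replaced by binary trees. Choose $b$ large enough that $ND\le N^b$ and $|F|\le(NM)^b$.
\end{proof}

\subsection{Amplification}
Let $F_1,\dots,F_t$ be monotone circuits with $M_1,\dots,M_t$ inputs. Their \emph{composition} $H$ is obtained from $F_1$ by replacing each input with the output of a separate copy of $F_2$, then each new input with the output of a separate copy of $F_3$, and so on.

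\begin{lemma}\label{lem:comp}\textbf{(composition)}:
The composition satisfies $w(H)=\prod_iw(F_i)$, and
\[
\prod_iM_i\le|H|\le\sum_i|F_i|\prod_{j<i}M_j,\qquad
\kappa(H)\le\sum_i|F_i|\prod_{j<i}w(F_j).
\]
\end{lemma}
\begin{proof}
There are $\prod_{j<i}M_j$ copies of $F_i$, which gives the size bounds. An accepting copy of $F_i$ needs at least $w(F_i)$ true inputs, and different copies have disjoint inputs. So $w(H)\ge\prod_iw(F_i)$. For the upper bounds, choose a smallest accepted set in $F_1$, do the same in the copies attached to the chosen inputs, and continue. This selects $\prod_{j<i}w(F_j)$ copies of $F_i$ and $\prod_iw(F_i)$ inputs of $H$. The true nodes of the selected copies form a certificate.
\end{proof}

\begin{theorem}\label{thm:circuits}\textbf{(hardness for monotone circuits)}:
For every $\eta\in(0,1/2)$ it is NP-hard to distinguish monotone circuits with $w(H)\le\kappa(H)\le|H|^\eta$ from those with $w(H)\ge|H|^{1-\eta}$.
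\end{theorem}
\begin{proof}
Fix an integer $t\ge(3b+1)/\eta$. Given a 3-CNF formula on $N$ variables, let $M$ be the power of two in $[N^t,2N^t)$. By adding unused variables we may assume that $N$ is large, so that $2^t\le M\le2^N$. Lemma \ref{lem:gap} gives a circuit $F$ with $|F|\le M^{2b}$. Let $H$ be the composition of $t$ circuits equal to $F$. It is constructed in polynomial time, and
\[
M^t\le|H|\le tM^{t-1+2b}\le M^{t+2b}.
\]
In particular, $|H|^\eta\ge M^{3b+1}$ and $|H|^{1-\eta}\le M^{t-1}$. If the formula is satisfiable, then $\kappa(H)\le tM^{2b}N^{bt}\le M^{3b+1}$. Otherwise $w(H)\ge(M/2)^t\ge M^{t-1}$.
\end{proof}

\begin{proof} \emph{(Theorem \ref{thm:main}):}
Take $H$ from Theorem \ref{thm:circuits} with $\eta=\eps/4$; we may assume that $|H|$ exceeds any given constant. Apply Lemma \ref{lem:network} with $W=1$. The optimum $C$ of the resulting network satisfies $2w(H)\le C\le2\kappa(H)$.

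Add $q=\lceil|H|^{2\eta}\rceil$ disjoint stars, each with $Z=\alpha=2$ and three spikes of amount $1$. Each is profitable and has optimum $2$. The whole network is solvable and elementary, has $n\le12|H|$ firms, and satisfies
\[
\sum_kC_k=2q,\qquad \NEC=1+\frac{C}{2q}.
\]
In the first case of Theorem \ref{thm:circuits}, $\NEC\le1+|H|^{-\eta}\le1+\eps$. In the second, $\NEC\ge\frac12|H|^{1-3\eta}>2n^{1-\eps}$. Thus $C_G\le4q$ in the first case and $C_G>4q\,n^{1-\eps}$ in the second, which proves both assertions.
\end{proof}

Composing circuits of decreasing sizes brings the lower bound still closer to $n$, under a stronger hypothesis. The proof is in Appendix \ref{app:proofs}.

\begin{theorem}\label{thm:eth}\textbf{(a finer bound)}:
There is a constant $\gamma$ such that, under ETH, no polynomial-time algorithm approximates $C_G$ within $n/2^{\gamma(\log\log n)^2}$ on all sufficiently large solvable networks. This holds even if all parameters are integers of size at most $3n$.
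\end{theorem}

We do not know whether a factor of $n/(\log n)^{\mathcal O(1)}$ is also hard. Up to such lower-order terms, the computational effect of cycles is now determined. Without cycles, each firm can compute nearly optimal contracts by itself, however many investors it has. With cycles, even a central planner who knows the whole network may be unable to avoid a loss almost proportional to the number of firms, although a scheme with almost no excess collateral exists.

\appendix
\section*{APPENDICES}
\section{Target Set Selection}\label{app:tss}
In target set selection, each vertex of an undirected graph has a threshold, and becomes active once that many of its neighbors are active. A \emph{target set} is a set of initially active vertices (seeds) that eventually activates the whole graph. A seed may be placed on any gate of a simulated circuit, so composition is of no use here. Instead we place circuits on the lines of a grid. The polynomial argument below is the one used for line percolation by Balister, Bollob\'as, Lee and Narayanan \cite{BBLN}, and the one-way connections follow Chen \cite{Chen}.

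\begin{theorem}\textbf{(hardness of target set selection)}:
For every $\eps\in(0,1/2)$ it is NP-hard to distinguish $n$-vertex graphs having a target set of size at most $n^\eps$ from those in which every target set has size at least $n^{1-\eps}$, even if all thresholds are $1$ or $2$.
\end{theorem}
\begin{proof}
Fix an integer $t\ge(2b+2)/\eps$. Given a formula with sufficiently many variables, choose $M$ and $F$ for this $t$ as in the proof of Theorem \ref{thm:circuits}. Create a vertex for each \emph{point} $x\in[M]^t$. For each $x$ and each $i\in[t]$, create a copy of the gates of $F$, \emph{owned} by $x$. Its input number $v$ is the point obtained by setting the $i$th coordinate of $x$ to $v$, and its output has a wire to $x$. AND gates have threshold $2$. OR gates and points have threshold $1$.

Replace each wire from $u$ to $v$ by new vertices $a,a',c$ with thresholds $1,1,2$ and edges $ua,ua',ac,a'c,cv$. Activating $u$ activates all three, so a seed on any of them can be moved to $u$. If none of them is a seed, none becomes active before $u$. We may thus assume that the seeds are points and gates, and that wires act in one direction only. The number of vertices satisfies $M^t\le n\le M^t(1+7t|F|)\le M^{t+2b+1}$. Hence $n^\eps\ge M^{2b+2}$ and $n^{1-\eps}\le M^{t-1}$.

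If the formula is satisfiable, let $Y$ be a smallest set accepted by $F$. The seeds $Y^t$ activate $[M]\times Y^{t-1}$, then $[M]^2\times Y^{t-2}$, and eventually all points and hence all vertices. Their number is at most $N^{bt}\le M^b\le n^\eps$.

Suppose that the formula is unsatisfiable and that some target set has fewer than $(M/2)^t$ seeds. Let $B$ consist of the points that are seeds or own a seeded gate, so $|B|<(M/2)^t$. By counting dimensions, some nonzero real polynomial $P$, of degree less than $M/2$ in each of $t$ variables, vanishes on $B$. A point $x\notin B$ becomes active only after one of its copies accepts. At that time more than $M/2$ points on an axis-parallel line through $x$ are already active. By induction $P$ vanishes on those points, hence on the line, and hence at $x$. So $P$ vanishes on $[M]^t$, which is impossible for a nonzero polynomial of these degrees. Every target set therefore has size at least $(M/2)^t\ge M^{t-1}\ge n^{1-\eps}$.
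\end{proof}

\section{Additional Proofs}\label{app:proofs}
\subsection{Proof for Section \ref{sec:char}}
\begin{proof} \emph{(Proposition \ref{prop:plans}):}
Fix a collateral matrix. Call an edge $(k,i)\notin S$ \emph{ready} at $S\subseteq E$ if
\[
y_i(S)\ge Z_i\qquad\text{and}\qquad c_{ki}\ge x_{ki}f_k\big(y_k(S)+x_{ki}\big).
\]
A set built from $\emptyset$ by adding ready edges is self-supporting.

Suppose that the collaterals cover the prices of a plan. List the edges of the openings, enterprise by enterprise in the order $\prec$, and then all other edges, always respecting the queues. Each edge $e=(k,i)$ is ready at the set $S$ of earlier edges. Assume inductively that all strategies not yet eliminated cooperate on $S$. In any remaining profile, switching $e$ from defect to cooperate makes it an invest edge with payoff at least $x_{ki}$. The switch only enlarges the set of invest edges, so it lowers no other payoff. By the tie-breaking rule, every remaining strategy that defects on $e$ is strictly dominated. Iterated elimination leaves only full cooperation, and the matrix is viable.

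Conversely, let the matrix be viable. Starting from $\emptyset$, add ready edges until none remains, and let $S$ be the result. We claim that cooperation on exactly $S$ is an equilibrium. A firm $i$ with $y_i(S)<Z_i$ defects everywhere, and is in default whatever she does, so she cannot gain. Now let $y_i(S)\ge Z_i$. After any deviation of $i$ in which $(k,i)$ is an invest edge, enterprise $k$ raises at most $y_k(S\cup\{(k,i)\})$. If $(k,i)\in S$, its present payoff is at least $x_{ki}$, and no deviation increases it. If $(k,i)\notin S$, it is not ready, so cooperating on it pays strictly less than $x_{ki}$. This proves the claim, and viability gives $S=E$.

The order in which the edges were added defines queues whose prices are covered by the collaterals. Let $\theta_i\ge0$ be the length of the shortest prefix of this order in which firm $i$ raises at least $Z_i$. If $i$ is in the opening of $k$ and $(k,i)$ is the $j$th edge, then $\theta_i<j\le\theta_k$. Ordering the firms by $\theta$, with ties broken arbitrarily, gives a plan.
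\end{proof}

\subsection{Proof for Section \ref{sec:networks}}
\begin{proof} \emph{(Proposition \ref{prop:cycles}):}
Set $Z_k=\alpha_k=1$ for all enterprises, and fix a directed cycle. Some firm $k_0$ on it has a second investor, since a spike can be reached from the cycle. Give amount $1$ to each edge that leaves a firm of the cycle but is not an edge of the cycle. Give amount $2-\delta$, where $0<\delta<1$, to the cycle edge leaving $k_0$. Give amount $2$ to all other edges.

Every enterprise can raise at least $2$, so it is profitable. Every opening consists of one investor, so ordering the firms by their distance to a spike yields a plan. By (\ref{eq:f}), a queue costs $0$, $\delta$ or $1$ according as its first amount is $2$, $2-\delta$ or $1$. Thus $\sum_kC_k=\delta$. In any plan, the first firm of the cycle cannot open with its investor along the cycle, and so pays $1$. Hence $\NEC\ge1/\delta$.
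\end{proof}

\subsection{Proof for Section \ref{sec:hard}}
\begin{proof} \emph{(Theorem \ref{thm:eth}):}
Given a 3-CNF formula on $N$ variables, put $\tau=\lceil\sqrt N\rceil$ and $r_1=\tau$. While $r_i>0$, let $m_i=\lceil r_i/b\rceil$ and $r_{i+1}=r_i-m_i$. Since $0\le r_{i+1}\le(1-1/b)r_i$, this produces $t=\mathcal O(\log N)$ positive integers $m_i$ with sum $\tau$.

Let $F_i$ be the circuit of Lemma \ref{lem:gap} with $2^{m_i}$ inputs, and let $H$ be the composition of $F_1,\dots,F_t$. It contains $2^{\tau-r_i}$ copies of $F_i$, each of size at most $N^b2^{r_i+b}$. Hence
\[
2^\tau\le|H|\le t(2N)^b2^\tau.
\]
By Lemma \ref{lem:comp}, $w(H)\le N^{bt}$ if the formula is satisfiable, and $w(H)\ge2^{\tau-t}$ otherwise.

Apply Lemma \ref{lem:network} with $W=|H|\le n$. Equation (\ref{eq:sim}) gives
\[
2Ww(H)\le C_G\le2Ww(H)+2|H|\le4Ww(H).
\]
The optima in the two cases are therefore separated by a factor of at least $2^{\tau-t-1}/N^{bt}\ge n/2^{\mathcal O(\log^2N)}$. Since $\log\log n\ge\frac12\log N$, this exceeds $n/2^{\gamma(\log\log n)^2}$ for a suitable absolute constant $\gamma$. The network is constructed in time $2^{\mathcal O(\sqrt N)}$. A polynomial-time approximation with the stated factor would thus decide 3-SAT in time $2^{\mathcal O(\sqrt N)}$, contrary to ETH.
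\end{proof}

\end{document}
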